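\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ovol}{\operatorname{0-vol}}
\newcommand{\tsp}{^{\rm t}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\cinf}{C^\infty}
\newcommand{\del}{\partial}
\newcommand{\barX}{{\bar X}}
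\newcommand{\Xev}{{\bar X}_{\rm ev}}
\newcommand{\vep}{\varepsilon}
\newcommand{\tS}{\tilde{S}}
\newcommand{\Rsc}{\calR^{\rm sc}}
\newcommand{\Nsc}{N^{\rm sc}}
\newcommand{\nh}{\tfrac{n}{2}}

\begin{document}

\title[Prescribing resonances]{Prescribing the resonances of an asymptotically hyperbolic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the entire resonance set of a smooth, even, asymptotically hyperbolic metric can be prescribed. In every dimension $n+1$, any conjugation-invariant multiset in $\{\re s<0\}$ that avoids $\frac n2-\bbN$ and is finite in vertical strips is exactly the set of nonzero scattering resonances of a negatively curved metric on the ball. In particular, there are such metrics whose only scattering resonance is the trivial one at $s=0$. The lower bounds known for manifolds hyperbolic near infinity therefore have no counterpart in the asymptotically hyperbolic class.
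\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be the interior of a compact manifold with boundary $\barX$, of dimension $n+1$. A metric $g$ on $X$ is \emph{asymptotically hyperbolic} if near the boundary it can be written as $\rho^{-2}(d\rho^2+h(\rho))$, with $h(\rho)$ a smooth family of metrics on $\del\barX$. It is \emph{even} if $h(\rho)$ is a smooth function of $\rho^2$. For even metrics the resolvent $R_g(s):=(\Delta_g-s(n-s))^{-1}$ continues meromorphically to $\bbC$ \cite{MM,Gui1,Vasy}. Its poles, with multiplicities, form the resonance set $\calR_g$.

Let $S_g(s)$ be the scattering matrix, $h=h(0)$, and $\Lambda=\frac12(\Delta_h+1)^{1/2}$. As in Borthwick \cite{Bor}, we put
\[
\tS_g(s):=\frac{\Gamma(s-\nh)}{\Gamma(\nh-s)}\Lambda^{n/2-s}S_g(s)\Lambda^{n/2-s},
\qquad d_k:=\dim\ker\tS_g(\nh+k).
\]
The \emph{scattering resonance} set $\Rsc_g$ is obtained from $\calR_g$ by adding $d_k$ copies of $\nh-k$ for each $k\in\bbN$. We write $\Nsc(r)$ for the number of its elements in $\{|s|\le r\}$.

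When the curvature is $-1$ outside a compact set, resonances are plentiful. Extending work of Guillop\'e-Zworski \cite{GZ} and Perry \cite{Perry}, Borthwick \cite{Bor} proved for compactly supported perturbations of convex cocompact hyperbolic manifolds that
\begin{equation}\label{bor.bound}
c\,B(X,g)\,r^{n+1}\le \Nsc(r)\le Cr^{n+1}
\end{equation}
for large $r$. Here $B(X,g)$ is $|\ovol(X,g)|$ in even dimensions and $|\chi(X)|$ in odd dimensions. The Poisson formula behind the lower bound was extended to all metrics hyperbolic near infinity in \cite{BP11}, and generic lower bounds were obtained in \cite{BCHP}. Outside this class there are counting results for warped-product ends \cite{BPh}, and J\'ez\'equel \cite{Jez1} proved the upper bound for real-analytic even ends.

It is pointed out in \cite[\S1]{Bor} that for general asymptotically hyperbolic metrics even the existence of resonances was unknown. We settle this question in the negative, by showing that resonances can be placed at will.

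For a non-trapping even metric, three constraints on $\Rsc_g$ are known. It is invariant under complex conjugation. It contains $0$, because constants are harmonic. Finally, by Vasy \cite{Vasy}, it has finitely many points in each vertical strip. In the half-plane $\re s<0$, and away from the points $\nh-\bbN$, there are no further constraints.

\begin{theorem}\label{main.thm}
Let $n\ge1$, and let $\calZ$ be a multiset in $\{\re s<0\}-(\nh-\bbN)$ that is invariant under conjugation and has finitely many elements in each vertical strip. Then there is a smooth, even, asymptotically hyperbolic metric $g=e^{2\phi}g_\bbH$ on the $(n+1)$-ball such that, with multiplicities,
\[
\Rsc_g=\{0\}\cup\calZ .
\]
Given $\vep>0$, $N\in\bbN$ and a compact subset of $\bbH^{n+1}$, we can arrange that $\phi$ vanishes on this subset, that $|\nabla^k\phi|\le\vep$ for $k\le N$, and that $\int|\phi|\,dg_\bbH\le\vep$.
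\end{theorem}

The case $\calZ=\emptyset$ gives the following.

\begin{theorem}\label{none.thm}
For each $n\ge1$ and $\vep>0$, the $(n+1)$-ball carries a smooth, even, asymptotically hyperbolic metric $g$, with sectional curvatures in $[-1-\vep,-1+\vep]$ and $B(X,g)\ne0$, for which $\Rsc_g=\{0\}$. In even dimensions $R_g(s)$ has a single pole, and in odd dimensions it is entire.
\end{theorem}

\medskip\noindent
\emph{Remarks:}
\begin{enumerate}
\item Although $\bbH^{n+1}$ has an entire resolvent in odd dimensions, it satisfies \eqref{bor.bound} through the numbers $d_k$. In Theorem~\ref{none.thm} these vanish too, for all $k\neq\nh$. In particular $\calR_g$ does not determine odd-dimensional hyperbolic space among even metrics, however tightly the curvature is pinched.
\item By \eqref{bor.bound} and \cite{Jez1}, Theorem~\ref{main.thm} is false if $\phi$ is required to have compact support, or if the end is required to be analytic. We do not prescribe resonances in $\re s\ge0$ or at the points $\nh-\bbN$.
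\item The closest precedents that we know concern other operators. Colin de Verdi\`ere \cite{CdV} prescribed finitely many eigenvalues of a compact manifold. J\'ez\'equel \cite{Jez2} prescribed the Ruelle resonances of a horseshoe by choosing a smooth weight. Christiansen \cite{Chr} found complex potentials with no resonances, by a symmetry argument that is not available for self-adjoint operators.
\end{enumerate}

\medskip
The construction corrects the resonances in one thin strip at a time. A small perturbation along a geodesic ray changes the scattering matrix in the next strip by an operator of rank one, up to a uniformly small error. The coefficient of this operator is a Laplace transform of the perturbation. It can be very large in the new strip and negligible in the half-plane already treated. Prescribing resonances thus becomes a problem of Oka type in one complex variable. Real resonances are also constrained by a Morse index, and are treated separately.

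In \S\ref{scm.sec} we compute the effect of a perturbation on the scattering matrix. In \S\ref{hf.sec} we show that no resonances are created at high frequency. The Taylor series of the metric at infinity is chosen in \S\ref{init.sec}. Real and complex resonances are placed in \S\ref{real.sec} and \S\ref{cx.sec}, and the theorems are proved in \S\ref{limit.sec}.

\section{Scattering matrix}\label{scm.sec}

From now on $X$ is the ball and $\rho\le1$ equals $2e^{-r}$ near the boundary, where $r$ is the hyperbolic distance to the origin. Thus $h$ is the round metric on $S^n$. Let $\Xev$ be $\barX$ with the smooth structure in which $\rho^2$ is a defining function. If $\phi\in\rho^2\cinf(\Xev)$ is real, then $g=e^{2\phi}g_\bbH$ is even. Indeed, $\rho^2g$ extends smoothly and symmetrically across $\rho=0$, and reduction to normal form respects this symmetry.

Fix an open cap $O\subset S^n$, smaller than a hemisphere. Let $\calG$ be the set of metrics of the above form that have curvature less than $-\frac12$ and satisfy $\phi=0$ on some neighborhood $U$ of $O$ in $\barX$. We may take $U$ as thin as we like, and on it we use upper half-space coordinates $(x,y)$.

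We put $s=-w$ and call the elements of $-\calZ$ \emph{targets}. A function or operator family $F(w)$ is \emph{real} if $F(\bar w)=\overline{F(w)}$. For $g\in\calG$, set
\[
J_w:=\Lambda^{-n/2-w},\qquad M(w):=\tS_g(n+w)=:J_wP(w)J_w .
\]
We use the following known facts, valid in a neighborhood of $\{\re w\ge0\}$.
\begin{itemize}
\item[(S1)] $M(w)$ is a real holomorphic family of pseudodifferential operators with principal symbol $1$, and $M\tsp=M$ \cite{JS,GrZ,Gui2}. For real $w$ it is self-adjoint with finite Morse index.
\item[(S2)] The Gohberg-Sigal multiplicity \cite{GS} of $w$ as a zero of $M$ is the multiplicity of $-w$ in $\Rsc_g$ \cite{BP02,Gui2,GN}.
\item[(S3)] The Poisson operator, which maps $f$ to the solution of $(\Delta_g+w(n+w))u=0$ with leading term $\rho^{-w}f$, is holomorphic. Its kernel is bounded, locally uniformly in $w$, by $C\bigl(\rho/(\rho^2+d_h(x,x')^2)\bigr)^{n+\re w}$ \cite{MM,JS,GrZ}.
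\item[(S4)] If $w\notin\bbN-\nh$ and $0\ne v\in\ker M(w)$, then $J_wv$ does not vanish on any open subset of $S^n$. Otherwise the corresponding solution $u$ would vanish to infinite order there, contradicting unique continuation at infinity \cite{Maz}.
\end{itemize}

Let $\calP_w$ be the Poisson operator composed with $J_w$. By (S3) and Sobolev embedding, for $v\in L^2(S^n)$ we have
\begin{equation}\label{P.bound}
|\calP_wv|\le C\rho^{-\sigma'}\norm v
\end{equation}
locally uniformly in a neighborhood of $\{0\le\re w<\sigma'\}$. If $0<\beta<\min(\re w,1)$, then $\norm{J_wv}_{C^\beta}\le C\norm v$. Comparing with the solution for constant boundary data then gives
\begin{equation}\label{P.holder}
|\rho^w\calP_wv(\rho,x)-J_wv(x)|\le C\rho^\beta\norm v .
\end{equation}

\subsection*{Conformal perturbations}
Let $g_\psi:=e^{2\psi}g$ and $\lambda:=s(n-s)=-w(n+w)$. Then
\[
e^{(n+3)\psi/2}(\Delta_{g_\psi}-\lambda)e^{-(n-1)\psi/2}=\Delta_g-\lambda+V,
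\]
where
\[
V=V_\psi:=-e^{-(n-1)\psi/2}\Delta_g\bigl(e^{(n-1)\psi/2}\bigr)-\lambda(e^{2\psi}-1).
\]
The linear part of $V_\psi$ is $L\psi$, with $L:=-\frac{n-1}2\Delta_g-2\lambda$. On $U$,
\begin{equation}\label{L.y}
Ly^{-2w}=nw(n+1+2w)\,y^{-2w}.
\end{equation}
Write $R=R_g$, let $R_V$ be the resolvent of $\Delta_g+V$, and let $M_\psi$ be the family $M$ for $g_\psi$. A solution $u$ of the unperturbed equation gives the solution $u-R_V(n+w)Vu$ of the perturbed one. Taking the coefficient of $\rho^{n+w}$ yields
\begin{equation}\label{M.diff}
M_\psi-M=\gamma(w)\,\calP_w\tsp\bigl(V-VR_V(n+w)V\bigr)\calP_w,
\quad \gamma(w):=\frac{-\Gamma(w+\nh)}{(2w+n)\Gamma(-w-\nh)}.
\end{equation}
This is valid if $V=O(\rho^{n+2\sigma})$ with $\sigma>\re w$. The zeros of $\gamma$ are the points of $\bbN-\nh$. The resolvent in \eqref{M.diff} is evaluated in the physical half-plane, so it is uniformly bounded on $L^2$ when $\norm V_\infty$ is small and $w$ is bounded.

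Each step of the construction starts from a number $\sigma_0>0$. We set
\[
\beta:=\tfrac14\min(\sigma_0,1),\qquad \kappa:=\beta/10,
\]
and take $\sigma\in(\sigma_0,\sigma_0+\kappa)$. Let $\calV\subset\cinf_0(U\cap X)$ be a finite-dimensional space of real functions. For real $a=(a_1,\dots,a_m)\in\cinf_0(t_0,\infty)^m$, put
\[
\hat a(w):=nw(n+1+2w)\int a(t)e^{2wt}\,dt .
\]
We use two kinds of perturbation $\psi_a$. In both, $t_0$ is so large that $\psi_a$ is supported away from the supports of the elements of $\calV$.

\emph{Layers.} Given real $\varphi_j\in\cinf(S^n)$, let
\[
\psi_a:=\rho^n\sum_ja_j(-\log\rho)\varphi_j(x),\qquad E_j(w):=J_w\varphi_jJ_w,\qquad b_\sigma:=\rho^{\sigma+n/2},
\]
and let $\calT:=X$.

\emph{Cones.} Given distinct $p_j\in O$, and $\chi_0\in\cinf_0(\{|x|<1\})$ with integral $1$, let
\[
\psi_a:=\sum_ja_j(-\log y)\chi_0\Bigl(\frac{x-p_j}y\Bigr),\qquad E_j(w):=e_j\otimes e_j,\qquad b_\sigma:=\rho^\sigma 1_\calT .
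\]
Here $e_j(v):=\bigl((y/\rho)^wJ_wv\bigr)(p_j)$. The set $\calT\subset U$ is the disjoint union of the cones $\calT_j=\{|x-p_j|\le y\le e^{-t_0}\}$, with a compact set containing the supports of the elements of $\calV$ adjoined to $\calT_1$.

In both cases $b_\sigma\rho^{-\sigma'}\in L^2\cap L^\infty$ for $\sigma'<\sigma$. We call $\psi$ \emph{small} if $g_\psi$ is even and $|\nabla^k\psi|\le\eta b_\sigma^2$ for $k\le N$, with $\eta$ sufficiently small and $N$ sufficiently large. In the case of cones we also require compact support. Similarly, $a$ is small if $|a^{(k)}|\le\eta e^{-2\sigma t}$ for $k\le N$. The notations $\psi\to0$ and $a\to0$ refer to these seminorms. If $a$ is small then so is $\psi_a$, but there is no bound on $\hat a(w)$ for $\re w>\sigma$.

\begin{lemma}\label{lead.lemma}
The following limits hold in operator norm, locally uniformly in $w$, and uniformly for $\xi\in\calV$ near $0$.
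\begin{enumerate}
\item In a neighborhood of $\{0\le\re w\le\sigma_0\}$, $M_{\xi+\psi}-M_\xi\to0$ as $\psi\to0$.
\item For $\sigma_0/2<\re w<\sigma_0+2\kappa$,
\[
M_{\xi+\psi_a}-M_\xi-\gamma\sum_j\hat a_jE_j\to0\qquad\text{as }a\to0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{P.bound} and \eqref{M.diff}. In (2) we have $V=V_\xi+V_{\psi_a}$. Since $\re w<2\sigma$, the operator $V_{\psi_a}\calP_w$ tends to zero as a map into $L^2(X)$. Hence all terms of \eqref{M.diff} that contain both $V_{\psi_a}$ and a resolvent tend to zero. So does the contribution of $V_{\psi_a}-L\psi_a=o(b_\sigma^4)$. What remains is $\gamma$ times the bilinear form
\[
\int_X(L\psi_a)\,\calP_wv\;\calP_wv'\,dg .
\]
By \eqref{P.holder} we may replace $\calP_wv$ by $\rho^{-w}J_wv$ for layers, and by $y^{-w}e_j(v)$ on $\calT_j$ for cones, and likewise for $v'$. For layers we also replace $L$ and $dg$ by their leading parts at $\rho=0$. The error is
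\[
o(1)\norm v\norm{v'}\int b_\sigma^2\rho^{\beta-2\re w}\,dg,
\]
and this integral converges because $2(\re w-\sigma)<\beta$. Integration by parts and \eqref{L.y} give the stated main term.
\end{proof}

\subsection*{Determinants}
On a compact set of $w$, choose a finite-rank spectral projection $\Pi_0$ of $\Delta_h$ such that $F_0:=\Pi_0(M-I)\Pi_0$ satisfies $\norm{M-I-F_0}\le\frac12$. For a real holomorphic family $M'$ near $M$, and for $f\in\bbC^m$, define
\begin{equation}\label{D.def}
D[M'](w,f):=\det\Bigl(I+\bigl(F_0+\gamma\textstyle\sum_jf_j\,e_j\otimes e_j\bigr)(M'-F_0)^{-1}\Bigr).
\end{equation}
This is affine in each $f_j$, with real holomorphic coefficients that depend continuously on $M'$. For any holomorphic $f(w)$, however large, the zeros of $D[M'](w,f(w))$ are those of $M'+\gamma\sum f_j\,e_j\otimes e_j$, with multiplicities.

If $w>0$ is not a target, let $i(w)$ be $1$ or $0$ according as the number of targets in $(0,w)$, counted with multiplicity, is even or odd. Our induction hypothesis is the following. A metric $g\in\calG$ \emph{satisfies $H(\sigma_0)$} if
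\begin{itemize}
\item[(a)] no target has real part $\sigma_0$, and $\Rsc_g$ agrees with $\{0\}\cup\calZ$ in $\{\re s\ge-\sigma_0\}$;
\item[(b)] $\dim\ker M(w)=1$ at each target with $\re w<\sigma_0$;
\item[(c)] $M(\sigma_0)$ has Morse index $i(\sigma_0)$.
\end{itemize}
Let $Z_0$ be the monic polynomial whose roots are the targets with $\re w<\sigma_0$. For small $\psi$, let $\Xi(\psi)\in\bbR[w]/(Z_0)$ be the class of $D[M_\psi](w,0)$. Under $H(\sigma_0)$ we have $\Xi(0)=0$. The next lemma will let us hold these zeros exactly in place.

\begin{lemma}\label{control.lemma}
If $g$ satisfies $H(\sigma_0)$, then $\calV$ can be chosen so that $d\Xi(0)$ restricts to an isomorphism from $\calV$ onto $\bbR[w]/(Z_0)$.
\end{lemma}
\begin{proof}
Let $w_i$ be the distinct roots of $Z_0$, and let $v_i$ span $\ker M(w_i)$. By (S4) there is a point $p\in O$ whose functional $e$ satisfies $e(v_i)\ne0$ for all $i$. The Schur complement of $M(w_i)+\vep\gamma\,e\otimes e$ on the kernel is $\vep\gamma\,e(v_i)^2+O(\vep^2)$. Thus the derivative of $D[\,\cdot\,](w_i,0)$ in the direction $\gamma\,e\otimes e$ is nonzero.

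Choose a scalar profile $a$ with all $\hat a(w_i)\ne0$, and let $\psi^\tau$ be the cone perturbation at $p$ with profile $a(\cdot-\tau)$. By \eqref{P.holder} and \eqref{M.diff}, the derivative of $D[M_\psi](w,0)$ in the direction $\psi^\tau$ has the form $e^{2w\tau}(G(w)+O(e^{-c\tau}))$ near each $w_i$, with $c>0$ and $G(w_i)\ne0$.

A nonzero linear functional on $\bbR[w]/(Z_0)$ is a combination of Taylor coefficients at the $w_i$. Its value on $d\Xi(0)\psi^\tau$ is therefore a nonempty sum of terms $e^{2w_i\tau}(\pi_i(\tau)+o(1))$, with nonzero polynomials $\pi_i$. Such a sum does not vanish for all large $\tau$. Hence the vectors $d\Xi(0)\psi^\tau$ span.
\end{proof}

\section{High-frequency estimates}\label{hf.sec}

Lemma~\ref{lead.lemma} applies only to bounded $w$. At high frequency $V$ has size $|s|^2$. Moreover our perturbations are not bounded in $\cinf(\Xev)$, so the usual stability of non-trapping estimates does not apply. We prove the following substitute.

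\begin{proposition}\label{hf.prop}
Let $g\in\calG$. There are $T_1$ and $N_1$ with the following properties.
\begin{enumerate}
\item If $\psi$ is small, then $g_\psi$ has no resonance with $\re s\ge-\sigma_0$ and $|\im s|\ge T_1$.
\item In the case of cones, let $\psi=\xi+\psi_a$ with $\xi\in\calV$ and $a$ small. If
\[
\sigma_0\le\re w\le\sigma_0+\kappa,\qquad |\im w|\ge T_1,\qquad |\hat a(w)|\le|w|^{-N_1},
\]
then $-w$ is not a resonance of $g_\psi$.
\end{enumerate}
\end{proposition}

Fix $\sigma'\in(\sigma_0,\sigma)$. For part (1), define $\iota v:=v/b_{\sigma'}$ on the Hilbert space $L^2(\calT)$. For part (2), define $\iota$ on $\bbC^m\oplus L^2(\calT)$ by
\[
\iota(c,v):=y^{-w}(c_j+y^\beta v)\quad\text{on }\calT_j .
\]

\begin{lemma}\label{fact.lemma}
For $|\im s|$ large we have $1_\calT R(s)1_\calT=\iota\,\bfR\,\iota\tsp$ with $\norm{\bfR}\le|s|^{N_0}$ for some $N_0$. This holds for $-\sigma_0\le\re s\le n+1$ in case (1), and for $\sigma_0\le\re w\le\sigma_0+\kappa$ in case (2).
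\end{lemma}
\begin{proof}
The metric $g$ is non-trapping. Vasy's theorem \cite{Vasy} (see also \cite[Ch.~5]{DZ}) states that, for $\re s$ in a compact interval, $|\im s|$ large, and $q>\frac{n+1}2-\re s$, the operator
\begin{equation}\label{vasy}
\rho^{-s}R(s)\rho^{s+2}:H^{q-1}(\Xev)\to H^q(\Xev)
\end{equation}
is holomorphic and polynomially bounded in $s$.

For layers we must bound $b_{\sigma'}Rb_{\sigma'}$ on $L^2$. Let $\re s=-\sigma_0$ and $q=\sigma_0+\frac{n+1}2+\vep$. On a dyadic shell in $\rho$, a derivative on $\Xev$ costs at most $C|s|\rho^{-2}$, and the smooth measure is comparable to $\rho^{n+2}dg$. For $k\ge q$, multiplication by $\rho^{-s-2}b_{\sigma'}$ on the shell therefore maps $H^k(X,g)$ to $H^{q-1}(\Xev)$ with norm $O(|s|^q\rho^{\sigma'-\sigma_0-2\vep})$. This is summable for small $\vep$. Also $\rho^sb_{\sigma'}H^q(\Xev)\subset L^2(X)$. We obtain a polynomial bound from $H^k$ to $L^2$. The $k$ derivatives are removed by iterating the resolvent identity at a fixed large real value of $s$. The Phragm\'en-Lindel\"of theorem then extends the bound to $-\sigma_0\le\re s\le n+1$.

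For cones, take $\chi\in\cinf(\Xev)$ supported in $U$ and equal to $1$ near $\bar\calT$. If $R_\bbH$ is the resolvent of $\bbH^{n+1}$, then
\[
R1_\calT=\chi R_\bbH1_\calT-R[\Delta_g,\chi]R_\bbH1_\calT .
\]
The kernel of $R_\bbH(s)$ is
\[
(yy')^s\bigl(|x-x'|^2+y^2+y'^2\bigr)^{-s}\Phi_s\bigl(\operatorname{sech}^2d(z,z')\bigr).
\]
By its Euler integral, the hypergeometric function $\Phi_s$ and its derivatives are polynomially bounded in $s$ on compact subsets of $[0,1)$. The part of $R_\bbH$ with $d\le1$ is polynomially bounded on $L^2$. It follows from \eqref{vasy} that
\[
R=R_\bbH+(yy')^sA\quad\text{on }\calT\times\calT,
\]
where $A$ is smooth up to $y=y'=0$, with polynomially bounded derivatives. This proves case (1).

For case (2), put $k(z,z'):=(yy')^{w}R(s;z,z')$. Its first summand is homogeneous of degree $2w$ about each $(p_j,p_j)$. Let $\beta':=\min(1,2\re w)\ge4\beta$, $z\in\calT_i$ and $z'\in\calT_j$. Up to a power of $|s|$ we have
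\begin{gather*}
|k(z,p_j)-k(p_i,p_j)|\le Cy^{\beta'},\\
|k(z,z')-k(z,p_j)-k(p_i,z')+k(p_i,p_j)|\le C\min(y,y')^{\beta'}\le C(yy')^{2\beta}.
\end{gather*}
In the second estimate we omit the part of $R_\bbH$ with $d\le1$, which contributes $(yy')^w$ times a bounded operator. Since $y^\beta\in L^2(\calT)$, these bounds give the four blocks of $\bfR$.
\end{proof}

We also need the Hadamard parametrix (cf.~\cite{Berard}), with an exponential rate that does not depend on its order.

\begin{lemma}\label{had.lemma}
Fix $N>n$ and $\vep>0$. For small $\psi$ there is a family $H(s)$, holomorphic for $\im s>0$, such that
\[
\norm{H(s)-R_V(s)}\le C|s|^{n-N}\qquad\text{for }\re s=n+1,\ \im s\ge1.
\]
For bounded $\re s$ and $\im s\ge1$, the part of $H$ with $d\le1$ has $L^2$ norm at most $C|s|^n$, and the rest has kernel bounded by $C|s|^ne^{(\vep-\re s)d}$. The constants are uniform in $\psi$.
\end{lemma}
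\begin{proof}
We work with the Cartan-Hadamard metric $g_\psi$ and conjugate at the end. Its distance function differs from the hyperbolic one by $O(1)$. Let $r=d(\cdot,z')$, let $S=\nabla^2r\ge0$, and let $\Theta$ be the volume density in normal coordinates.

Differentiate the Riccati equation $\nabla_{\del_r}S=-S^2-\mathrm{Rm}(\cdot,\del_r)\del_r$ a total of $k$ times, and commute the derivatives with $\nabla_{\del_r}$. Each term containing $\nabla^kS$ is $-S$ acting on one index of $\nabla^kS$, so it does not increase $|\nabla^kS|$. The other terms have lower order. By induction, $|\nabla^kS|\le C_kr^{C_k}$ for $r\ge1$.

The Hadamard coefficients of $\Delta-n^2/4$ are $u_j=\Theta^{-1/2}v_j$, where $v_0=1$ and
\[
\del_r\log\Theta=\operatorname{tr}S-\frac nr,\qquad
\del_r(r^jv_j)=c_jr^{j-1}\Theta^{1/2}(\Delta-\tfrac{n^2}4)u_{j-1}.
\]
The same argument bounds all derivatives of $\log\Theta$ and of $v_j$ by powers of $r$. The curvature tends to $-1$ at infinity, uniformly in $\psi$, and a geodesic spends bounded time in any compact set. So Riccati comparison gives $\Theta\ge ce^{(n-\vep)r}$. Consequently $|\nabla^ku_j|\le C_{jk}e^{(\vep-n/2)r}$.

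Let $F_j(r)$ be the kernel of $j!\,(\Delta_{\bbR^{n+1}}+(s-\nh)^2)^{-j-1}$, continued to $\im s>0$. It is a Bessel function, bounded for $r|s|\ge1$ by $C|s|^{n/2-1-j}r^{j-n/2}e^{(n/2-\re s)r}$. The sum $H:=\sum_{j\le N}u_jF_j$ has the stated bounds, after adjusting $\vep$. It satisfies \cite[\S17.4]{Hor}
\[
(\Delta-\lambda)H=I+\bigl((\Delta-\tfrac{n^2}4)u_N\bigr)F_N .
\]
For $\re s=n+1$, Schur's test bounds the last operator by $C|s|^{n-N}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hf.prop}]
We may assume that $\im s$ is large and positive, and that $\re s\le\nh$. A resonance gives a nonzero solution of $u=-RVu$, so it suffices to invert $I+\bfR\,\iota\tsp V\iota$.

Cut $\psi$ off smoothly between depths $\ell$ and $\ell+1$, where depth means $-\log\rho$ for layers and $-\log y$ for cones. The truncation is again small, uniformly in $\ell$. Let $V_<$ be its potential, $H$ its parametrix, and $V_>:=V-V_<$. Let $\chi$ be the indicator function of a ball of radius $\ell+O(1)$ containing the support of $V_<$, and put
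\[
\calE(s):=\chi(H-R+RV_<H)\chi .
\]
By the resolvent identity, $\norm\calE\le C|s|^{n+2-N}$ on $\re s=n+1$. Apply Lemma~\ref{fact.lemma} for layers, with $\sigma_0+2$ in place of $\sigma_0$, together with Lemma~\ref{had.lemma}. This gives $\norm\calE\le Ce^{C_0\ell}|s|^{C_0}$ on the half-strip $-\sigma_0-2\le\re s\le n+1$, where $C_0$ does not depend on $N$. By the Phragm\'en-Lindel\"of theorem, after increasing $C_0$,
\[
\norm{\calE(s)}\le C_Ne^{C_0\ell}|s|^{C_0-N/(n+3+\sigma_0)}\qquad\text{for }\re s\ge-\sigma_0-1 .
\]

Now take $\ell=C_1\log|s|$. For any $C_1$ we can choose $N$ so that $\calE$ is smaller than any given negative power of $|s|$. Since
\[
(I+\chi RV_<)(I-\chi HV_<)=I-\calE V_<,
\]
the Fredholm operator $I+\chi RV_<$ is invertible. It follows that
\begin{equation}\label{inv.trunc}
(I+\bfR\,\iota\tsp V_<\iota)^{-1}=I-\bfR\,\iota\tsp(V_<-V_<HV_<)\iota+O(1).
\end{equation}

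We estimate this using $|V_<|+|V_>|\le C|s|^2b_\sigma^2$ and $e^{d(z,z')}\le C/(\rho\rho')$. In case (1) we get
\[
\norm{\iota\tsp(V_<-V_<HV_<)\iota}\le C|s|^{n+4},\qquad
\norm{\iota\tsp V_>\iota}\le C|s|^2e^{-2(\sigma-\sigma')\ell}.
\]
In case (2) we have $\re w-\sigma<\kappa$ and $\beta=10\kappa$. Taking $\vep<\kappa$, we get
\[
\norm{\iota\tsp(V_<-V_<HV_<)\iota}\le C|s|^{n+4}e^{6\kappa\ell},\qquad
\norm{\iota\tsp V_>\iota}\le C|s|^2e^{-8\kappa\ell}+C|\hat a_>(w)|.
\]
Here $a=a_<+a_>$ is the corresponding splitting of the profile. The last term is the linear part of the entries $\int_{\calT_j}V_>y^{-2w}\,dg$, and every other contribution gains a factor $y^\beta$. Integrating by parts in $\hat a_<$ gives
\[
|\hat a_>|\le|\hat a|+|\hat a_<|\le C|s|^{2-N_1}e^{2\kappa\ell}.
\]

In both cases we choose first $C_1$, then $N$ and $N_1$, and finally $T_1$, so that the product of \eqref{inv.trunc} with $\bfR\,\iota\tsp V_>\iota$ has norm at most $\frac12$. A Neumann series completes the proof.
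\end{proof}

\begin{corollary}\label{stab.cor}
If $g$ satisfies $H(\sigma_0)$, $\psi$ is small, $g_\psi\in\calG$ and $\Xi(\psi)=0$, then $g_\psi$ satisfies $H(\sigma_0)$.
\end{corollary}
\begin{proof}
By Proposition~\ref{hf.prop} we need only consider $|\im s|\le T_1$. For $0\le\re s\le n$, away from $0$, the kernel of $R(s)$ is bounded at distance at least $1$ from the diagonal \cite{MM}. So $b_\sigma Rb_\sigma$ is bounded, and a Neumann series excludes resonances. The numbers $d_k$ with $k<\nh$ are unchanged, since $\psi=o(\rho^n)$.

In the remaining region, which includes a disc about $0$, we use (S2), Lemma~\ref{lead.lemma}(1) and Rouch\'e's theorem. The zeros of $M_\psi$ lie near those of $M$, with the same total multiplicities. The simple zero near $0$ is at $0$, because constants are harmonic. The others have not moved, because $\Xi(\psi)=0$. Conditions (b) and (c) persist by continuity.
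\end{proof}

\section{The initial metric}\label{init.sec}

Compactly supported perturbations do not change $M(w)$ for $w\in\bbN-\nh$. These operators must therefore be chosen correctly at the start.

\begin{proposition}\label{init.prop}
For small $\sigma_0>0$ there is an arbitrarily small $\phi$, with respect to the layer weight, such that $e^{2\phi}g_\bbH\in\calG$ satisfies $H(\sigma_0)$ and
\begin{equation}\label{jets}
M(w)\text{ is invertible with Morse index }i(w)\text{ for all positive }w\in\bbN-\nh .
\end{equation}
\end{proposition}
\begin{proof}
For $g_\bbH$, the operator $P(w)$ acts on spherical harmonics of degree $l$ as multiplication by $2^{-n-2w}\Gamma(l+n+w)/\Gamma(l-w)$. Thus $g_\bbH$ satisfies $H(\sigma_0)$ if $\sigma_0$ is less than $\frac14$ and less than the real part of every target.

We choose a series $\phi\sim\sum_{k>n/2}\rho^{2k}\phi_k$, with $\phi_k=0$ on $O$, one term at a time. Let $w=k-\nh$. By \cite{GrZ}, $P(w)$ is a self-adjoint differential operator of order $2k$ with positive principal symbol. It is a multiple of the obstruction to solving the eigenvalue equation formally in $\rho^{-w}\cinf(\Xev)$. So it depends only on the $\phi_j$ with $j\le k$, and does so locally. The function $\phi_k$ first enters $V_\phi$ through the term $nw(n+1+2w)\rho^{2k}\phi_k$. Hence $P(w)=P'+c_k\phi_k$, where $c_k\ne0$ and $P'$ does not depend on $\phi_k$.

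On $O$, the operator $P'$ is conformally equivalent to a positive multiple of the Euclidean $\Delta^k$. Its quadratic form is thus positive on nonzero $H^k$ functions supported in $\bar O$. Let $\varphi\ge0$ be smooth with zero set $\bar O$. By G\aa rding's inequality and compactness, $P'+\tau\varphi$ is positive definite for large $\tau$. This settles the case $i(w)=0$.

If $i(w)=1$, subtract in addition a large multiple of the form $|u(p)|^2$, with $p\notin\bar O$. This form is bounded on $H^k$ and has rank one, so the result is invertible with index $1$. The same holds when the point mass is replaced by a narrow bump.

Finally, put $\phi=\sum\rho^{2k}\phi_k\chi(\rho/\vep_k)$, where $\chi\in\cinf_0(\bbR)$ equals $1$ near $0$ and $\vep_k\to0$ rapidly. Since $2k\ge n+1>n+2\sigma$, we can make $\phi$ as small as we like. Corollary~\ref{stab.cor} applies, with $Z_0=1$.
\end{proof}

\section{Real resonances}\label{real.sec}

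Assume that $g$ satisfies $H(\sigma_0)$ and \eqref{jets}. Choose
\[
\sigma_0+\kappa/2<\sigma_2<\sigma_3<\sigma_0+\kappa
\]
so that no target has real part in $[\sigma_2,\sigma_3]$, and let $I:=[\sigma_0,\sigma_3]$. We write $\mu_1\le\mu_2$ for the first two min-max values of a self-adjoint operator.

\begin{proposition}\label{real.prop}
There are $\sigma>\sigma_0$ and an arbitrarily small $\psi\in\cinf_0(X)$ such that $g_\psi$ satisfies $H(\sigma_0)$, $\mu_2(M_\psi)>0$ on $I$, and the zeros of $M_\psi$ in $I$ are exactly the targets in $I$, with multiplicities.
\end{proposition}
\begin{proof}
We first find a multiplication operator whose addition to $P(w)$ has the desired effect. Let $I_0$ consist of $\sigma_0$ and the points of $I\cap(\bbN-\nh)$. Near $I_0$ we already have $\mu_2(P)>0$, and $\mu_1(P)$ has the sign required by $i(w)$.

Point evaluation is bounded on the form domain $H^{n/2+w}$. Let $P_{\tau,p}$ be the operator obtained from $P(w)$ by subtracting the form $\tau|u(p)|^2$. By interlacing, $\mu_2(P_{\tau,p})\ge\mu_1(P)$, so $\mu_1(P_{\tau,p})$ is simple whenever it is less than $\mu_1(P)$. Testing on constants shows that this holds for all $w\in I$ and $p\in S^n$ once $\tau$ equals a large number $\tau_0$. It holds for all $\tau>0$ if some ground state of $P(w)$ is nonzero at $p$.

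At $w_0\in I_0$, pick such a point $p$, and pick $\tau_1>0$ so small that $P_{\tau,p}$ is invertible for $\tau\le\tau_1$. For $w$ near $w_0$ this remains true, and $\mu_1(P_{\tau,p})$ remains simple for $\tau_1/2\le\tau\le\tau_0$. Since $S^n$ is connected, we can choose continuous $\tau(w)$ and $p(w)$, and a neighborhood $I_1$ of $I_0$, with these properties:
\begin{itemize}
\item $\tau=0$ near $I_0$;
\item $P_{\tau,p}$ is invertible with index $i(w)$ on $\bar I_1$;
\item $\mu_1(P_{\tau,p})$ is simple on $I-I_1$.
\end{itemize}
Replace the point masses by narrow bumps and use a partition of unity in $w$. The same properties then hold for a smooth family $P+\sum f_j(w)\varphi_j$, with $f_j=0$ near $I_0$.

Now add a smooth scalar function $c(w)$, vanishing on $I_1$, so that $\mu_2+c>0$ and $\mu_1+c$ vanishes exactly at the targets, to the prescribed orders. The definition of $i(w)$ makes the signs consistent. Absorbing $c$ into the sum, we obtain a family
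\[
M+\sum_jf_jE_j
\]
with the desired behavior on $I$. Its lowest eigenvalue near a target is comparable to that of $P+\sum f_j\varphi_j$, and so vanishes to the same order.

We also let $c$ depend affinely on a parameter $\theta$, by adding cut-off monomials at the targets. These are chosen so that the Taylor coefficients of $\mu_1(M+\sum f_jE_j)$ that are required to vanish form a local coordinate system at $\theta=0$.

Next we realize the $f_j$ by a layer. Choose $\sigma>\sigma_0$ so that they vanish on $[\sigma_0,\sigma]$. Fix a nonzero $a_0\ge0$ in $\cinf_0(t_0,\infty)$, and put $z=e^{2w}$. The function $f_j/(\gamma\hat a_0)$ is smooth on $I$. Extend it by zero to the union of the disc $\{|z|\le e^{2\sigma}\}$ and the segment $[e^{2\sigma},e^{2\sigma_3}]$. Apply Mergelyan's theorem to a high derivative and integrate. This gives real polynomials $\sum q_kz^k$ that approximate the function in any fixed $C^N$ norm. By Cauchy's estimates, $\sup_k|q_k|e^{2\sigma k}\to0$. The profiles $a_j:=\sum_kq_ka_0(\cdot-k)$ therefore satisfy
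\[
a_j\to0,\qquad \gamma\hat a_j\to f_j\ \text{ in }C^N(I).
\]
We take them affine in $\theta$.

Take $\calV$ from Lemma~\ref{control.lemma} and put $\psi=\xi+\psi_a$. By Lemma~\ref{lead.lemma} and Cauchy's estimates, $M_\psi\to M_\xi+\sum f_jE_j$ in $C^N(I)$, and $\Xi(\psi)\to\Xi(\xi)$. Consider the map that sends $(\xi,\theta)$ to $\Xi(\psi)$ together with the relevant Taylor coefficients of $\mu_1(M_\psi)$. It converges uniformly to a map that vanishes at the origin and has an invertible, block triangular differential there. By Brouwer's theorem it has zeros tending to the origin.

At such a zero, $\mu_1(M_\psi)$ vanishes to the required orders at the targets. It has no further zeros in $I$ if $N$ exceeds these orders. Corollary~\ref{stab.cor} gives $H(\sigma_0)$.
\end{proof}

\section{Complex resonances}\label{cx.sec}

Now let $g$ be the metric produced by Proposition~\ref{real.prop}. It may have acquired many non-real resonances with $\re s<-\sigma_0$, but by \eqref{vasy} only finitely many in each strip.

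\begin{proposition}\label{cx.prop}
There are $\sigma>\sigma_0$ and an arbitrarily small $\psi\in\cinf_0(X)$ such that $g_\psi$ satisfies $H(\sigma_2)$.
\end{proposition}

Let $Z$ be the monic polynomial whose roots are the targets with $\sigma_0<\re w<\sigma_2$. Choose $\sigma\in(\sigma_0,\sigma_2)$ and $T$ so that all targets and zeros of $M$ with $\re w\in I$ satisfy $\re w>\sigma$ and $|\im w|<T$. Put
\begin{gather*}
Q:=(\sigma_0,\sigma_3)+i(-T-1,T+1),\\
\Omega:=\{\re w<\sigma_3\}-\bigl([\sigma,\sigma_3]+i[-T,T]\bigr),\qquad Y:=Q\cap\Omega .
\end{gather*}
Then $Q\cup\Omega$ is a half-plane, and $Y$ is a collar along three sides of the rectangle $Q$. Both $\bar Y$ and $\bar Y\cup I$ have connected complement.

Let $Q'$ be a small symmetric neighborhood of $\bar Q$. Let $D_0(w,f)$ be affine in each of $f_1,\dots,f_m$, with real holomorphic coefficients on $Q'$. Denote by $\calD_\delta$ the set of such functions whose coefficients are within $\delta$ of those of $D_0$ on $Q'$. It is convex, and compact for locally uniform convergence.

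\begin{lemma}\label{oka.lemma}
Assume that
\begin{itemize}
\item[(i)] $D_0(w,0)/Z(w)$ is holomorphic and nonzero near $\bar Y\cup I$, and $d_fD_0(w,0)\ne0$ at the real roots of $Z$;
\item[(ii)] $D_0(w,\cdot)$ is non-constant for each non-real $w\in Q'$.
\end{itemize}
Then the following holds for all small $\delta$. For any $\eta>0$ and $N$, there are $t_1$ and a continuous map $D\mapsto a$ from $\calD_\delta$ to real profiles in $\cinf_0(t_0,t_1)^m$ such that
\begin{enumerate}
\item $|a^{(k)}|\le\eta e^{-2\sigma t}$ for $k\le N$, and $|\hat a|\le\eta(1+|w|)^{-N}$ on $\bar\Omega\cap\{\sigma_0\le\re w\le\sigma_2\}$;
\item $D(w,\hat a(w))/Z(w)$ is holomorphic and nonzero on $\bar Q\cap\{\re w\le\sigma_2\}$;
\item $d_fD(w,\hat a(w))\ne0$ at the roots of $Z$, and $\hat a(w)=O(\delta)$ at the real roots.
\end{enumerate}
\end{lemma}

Step 2 below is an instance of the method of sprays and Cartan gluing from Oka theory \cite{For}. The particular spray is the one used for complements of graphs in \cite{BL}.

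\begin{proof}
\emph{Step 1: a solution on $\bar Q$.}
Choose $\vep_1>0$ so that $|D(w,f)/D_0(w,0)-1|\le\frac1{10}$ for $w\in\bar Y$, $\max|f_j|\le\vep_1$ and $D$ near $D_0$. Call a zero of $D_0(w,f)$ \emph{regular} if $d_fD_0\ne0$ there. A non-constant polynomial that is affine in each variable has no repeated factor. By (ii), for each non-real $w$ there are therefore regular zeros, and the other zeros have codimension at least two in $\bbC^m$.

At each non-real root of $Z$, pick a regular zero and solve for one variable. This gives a germ $f(w)$ with $D_0(w,f(w))=Z(w)$. We choose these germs symmetrically, and take the germ $0$ at real roots. By Runge's theorem with interpolation, there is a real polynomial map $f^0$ that agrees with these germs to high order and is as small as we like near $\bar Y\cup I$. Put $F(w):=D_0(w,f^0(w))$. Then $F/Z$ is holomorphic, and it is nonzero on $\bar Y\cup I$ and at the roots of $Z$.

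We can make the remaining zeros of $F$ regular by adding $Z^2(\alpha+\alpha'w)$ to $f^0$, with small generic $\alpha,\alpha'\in\bbR^m$. Indeed, for non-real $w$ the map $(\alpha,\alpha')\mapsto\alpha+\alpha'w$ is a bijection onto $\bbC^m$. The bad pairs thus form a smooth image of an analytic set of real dimension at most $2m-2$.

Let $\zeta\in\bar Q$ be such an unwanted zero, of order $k$, and put $q:=(w-\zeta)^k(w-\bar\zeta)^k$. Choose $j$ so that $B(w):=\del_{f_j}D_0(w,f^0(w))$ is nonzero at $\zeta$. Since $q>0$ on $\bbR$, there is a real polynomial $l$ that approximates a branch of $\log q$ near $\bar Y$, and for which $(e^l-q)/B$ is holomorphic near $\bar Q$. Add
\[
\frac Fq\cdot\frac{e^l-q}B
\]
to $f^0_j$. This replaces $F$ by $Fe^l/q$. The added term is as small as we like on $\bar Y$. It vanishes at the other zeros of $F$, which therefore remain regular. After finitely many such moves, $F/Z$ has no zeros on $\bar Q$, and $\max|f_j^0|<\vep_1$ on $\bar Y$.

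The zeros at the roots of $Z$ are regular. For $D\in\calD_\delta$, the implicit function theorem therefore gives a real polynomial correction to $f^0$, continuous in $D$ and of size $O(\delta)$, after which $D(w,f^0(w))$ is divisible by $Z$. If $\delta$ is small, the quotient has no zeros on $\bar Q$ and the bound on $\bar Y$ persists.

\emph{Step 2: extension to the half-plane.}
In this step all functions are real, holomorphic, continuous up to the boundary, and continuous in $D$. Let
\[
\omega(w):=nw(n+1+2w)\exp\bigl(2(t_0+1)w-(\sigma_3+1-w)^{1/2}\bigr).
\]
Every function $c$ on $Y$ splits linearly as $c=c_Q+c_\Omega$, with
\[
|c_Q|\le C\norm c_\infty\ \text{ on }Q,\qquad |c_\Omega|\le C\norm c_\infty|\omega|\ \text{ on }\Omega .
\]
To see this, take a symmetric cutoff $\chi$ equal to $1$ near $Q-\Omega$ and to $0$ near $\Omega-Q$. Let $u$ be the Cauchy transform of $1_Y(c/\omega)\bar\del\chi$, and put $c_\Omega=\chi c-\omega u$ and $c_Q=(1-\chi)c+\omega u$.

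We now replace the components $f_j^0$ one at a time. Freeze the other components, and write $D=A+Bf_j$ and $F=A+Bf^0_j$. For a function $v$, define
\[
\Psi(v):=f_j^0+F\,\frac{e^{vB}-1}B,\qquad\text{so that}\qquad A+B\Psi(v)=Fe^{vB}.
\]
Replacing $f^0_j$ by $\Psi(v)$ on $Q$ changes neither the zeros of $F$ nor the values of $f_j^0$ at these zeros.

On $\bar Y$ we have $|Bf^0_j/A|<\frac12$. So $v_*:=-B^{-1}\log(1+Bf_j^0/A)$ is holomorphic on $Y$, and
\[
\Psi(v_*+v)=A\,\frac{e^{vB}-1}B=Av+O(|v|^2).
\]
Choose a polynomial $p$ with $1-Ap$ small on $\bar Y$, and then a polynomial $v_1$ with $|v_1-v_*|\le\eta'$ on $\bar Y$. By Mergelyan's theorem and a partition of unity on $\calD_\delta$, both can be chosen continuously in $D$. For small $\eta'$, the map
\[
c\mapsto c_Q+\Psi(v_1-p\,c_Q)=(1-Ap)c_Q+O(\eta'+\norm c_\infty^2)
\]
is a contraction on a ball of radius $O(\eta')$ in the space of functions on $Y$. Its fixed point satisfies $\Psi(v_1-p\,c_Q)=c_\Omega$ on $Y$. These two functions therefore glue to a function $f_j$ on $Q\cup\Omega$, with $|f_j|\le C\eta'|\omega|$ on $\Omega$. The constant does not depend on $\eta'$. In particular $|f_j|\le\vep_1$ on $\bar Y$ for small $\eta'$, and we can go on to the next component.

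\emph{Step 3: the profiles.}
We now have a function $f$ on $\{\re w\le\sigma_3\}$ such that $f/\omega$ is bounded, and is as small as we like on $\bar\Omega$. By Laplace inversion $f=\hat a$, where $a$ is real, smooth, and supported in $[t_0+1,\infty)$. Integrating along $\re w=\sigma$ gives the bounds on $a$ in (1). Integrating along $\re w=\sigma_3$ gives $a^{(k)}=O(e^{-2\sigma_3t})$ for all $k$, uniformly in $D$.

Cut $a$ off near a large value $t_1$. As $t_1\to\infty$, this changes $\hat a$ by $o(1)(1+|w|)^{-N}$ for $\sigma_0\le\re w\le\sigma_2$. Restore the class of $\hat a$ modulo $Z$ by adding an element, also $o(1)$, of a fixed finite-dimensional space of profiles. Since $\calD_\delta$ is compact, (1)--(3) hold for large $t_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cx.prop}]
We first choose the points $p_j$ so that $D_0:=D[M]$ satisfies the hypotheses of Lemma~\ref{oka.lemma}. Fix $w\in\bar Q$ and regard \eqref{D.def} as a polynomial in the variables $\gamma f_j$. We claim that it is non-constant for a suitable finite set of points.

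Suppose that $M(w)$ is invertible. The polynomial is then a nonzero multiple of $\det(\delta_{ij}+\gamma f_iG_{ij})$, where $G_{ij}=e_i(M^{-1}e_j)$ is symmetric. Its terms of degrees one and two show that it is constant only if $G=0$. Up to nonzero factors, $G_{ij}$ is the value at $(p_i,p_j)$ of the continuous kernel of $J_wM^{-1}J_w$. This operator is elliptic, so its kernel does not vanish identically on $O\times O$.

Suppose that $M(w)$ is not invertible. By \eqref{jets}, $w\notin\bbN-\nh$. By (S4) there are points for which $(e_j)$ maps $\ker M(w)$ isomorphically onto $\bbC^{\dim\ker M(w)}$. Then $\sum e_j\otimes e_j$ is nondegenerate on the kernel, so $M+\vep\sum e_j\otimes e_j$ is invertible for small $\vep\ne0$. This proves the claim. At a real target the kernel is one-dimensional, and we also get $d_fD_0(w,0)\ne0$.

Being non-constant is an open condition in $w$, and it persists when points are added. So one finite set of points works on a neighborhood $Q'$ of $\bar Q$. This gives (ii). Condition (i) follows from Proposition~\ref{real.prop} and the choice of $\sigma$ and $T$.

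Take $\calV$ from Lemma~\ref{control.lemma}. For $D\in\calD_\delta$ and $\xi\in\calV$ with $|\xi|\le\vep$, let $a=a(D)$ be given by Lemma~\ref{oka.lemma}, and put
\[
\psi:=\xi+\psi_a,\qquad M^\flat:=M_\psi-\gamma\sum_j\hat a_j\,e_j\otimes e_j .
\]
By Lemma~\ref{lead.lemma}, $M^\flat\to M_\xi$ on $Q'$ and $\Xi(\psi)\to\Xi(\xi)$ as $a\to0$, regardless of the size of $\hat a$. Choose $\delta$, then $\vep$, then $\eta$ and $N$. The continuous map
\[
(D,\xi)\mapsto\bigl(D[M^\flat],\ \xi-d\Xi(0)^{-1}\Xi(\psi)\bigr)
\]
then sends $\calD_\delta\times\{|\xi|\le\vep\}$ into itself. By the Schauder-Tychonoff theorem it has a fixed point, and we take the corresponding $\psi$.

Since $\Xi(\psi)=0$, Corollary~\ref{stab.cor} gives $H(\sigma_0)$. The strip $\sigma_0\le\re w\le\sigma_2$ splits into three regions.
\begin{itemize}
\item For $|\im w|\le T$, the zeros of $M_\psi$ are those of $D[M^\flat](w,\hat a(w))=D(w,\hat a(w))$. These are the roots of $Z$, with multiplicities.
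\item For $T\le|\im w|\le T_1$, $\hat a$ is small. So $M_\psi$ is close to $M$ and is invertible.
\item For $|\im w|\ge\max(T,T_1)$, there are no zeros by Proposition~\ref{hf.prop}(2).
\end{itemize}
This proves (a). At a root of $Z$ we have $d_fD\ne0$, so some rank-one perturbation of $M_\psi$ is invertible. This proves (b).

At a real root, $\hat a=O(\delta)$. So $M_\psi$ is close to $M$ there, and $\mu_2(M_\psi)>0$. The Morse index is constant between roots. It therefore stays in $\{0,1\}$ on $[\sigma_0,\sigma_2]$, and changes exactly at the roots of odd multiplicity. This proves (c).
\end{proof}

\section{The limiting metric}\label{limit.sec}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Let $g_0=e^{2\phi_0}g_\bbH$ be given by Proposition~\ref{init.prop}, and apply Propositions~\ref{real.prop} and \ref{cx.prop} alternately. All these perturbations have compact support, so \eqref{jets} is preserved. We obtain metrics $g_j=e^{2\psi_j}g_{j-1}\in\calG$ satisfying $H(\tau_j)$, where
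\[
\tau_{j+1}\ge\tau_j+\tfrac1{80}\min(\tau_j,1).
\]
Thus $\tau_j\to\infty$. We may require that $\phi_0$ and all $\psi_j$ vanish on the given compact set, that $\phi_0$ satisfies the bounds of the theorem with $\vep/2$, and that
\[
|\nabla^k\psi_j|\le2^{-j-1}\vep\rho^{2\tau_{j-1}}\quad(k\le N+j),\qquad
\int|\psi_j|\,dg_\bbH\le2^{-j-1}\vep .
\]
Then $\sum\psi_j$ converges in $\cinf(\barX)$ to a function that vanishes to infinite order at the boundary. So $\phi:=\phi_0+\sum\psi_j$ belongs to $\rho^2\cinf(\Xev)$ and satisfies the stated bounds, and $g:=e^{2\phi}g_\bbH$ is even.

Take $g_0$ as the background metric. The potentials $V_j$ of the $g_j$ converge to that of $g$ in $\rho^AL^\infty$ for every $A$. By \eqref{M.diff}, the families $M$ for $g_j$ converge to that for $g$, locally uniformly near $\{\re w\ge0\}$. On each compact set their zeros are eventually $0$ and the targets. The limit family has discrete zeros. By the operator form of Rouch\'e's theorem \cite{GS}, it has the same zeros with the same multiplicities.

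For $\re s>0$, apply the same theorem to the invertible families $I+b_1R_{g_0}(s)V_jb_1^{-1}$, with the layer weight $b_1$. It shows that $g$ has no resonances there. Finally, $d_k=0$ for $k<\nh$, as for $g_\bbH$, because $\phi=O(\rho^{n+1})$. Hence $\Rsc_g=\{0\}\cup\calZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{none.thm}]
Apply Theorem~\ref{main.thm} with $\calZ=\emptyset$, $N=2$, and a sufficiently small $\vep$. The curvature is then as close to $-1$ as we like. If $n$ is even, then $B(X,g)=\chi(X)=1$. In this case the point $0\in\Rsc_g$ is accounted for by $d_{n/2}\ge1$, so $\calR_g$ is empty.

If $n$ is odd, then $\calR_g=\{0\}$. Since $\phi=O(\rho^{n+1})$,
\[
\ovol(X,g)=\ovol(\bbH^{n+1})+\int\bigl(e^{(n+1)\phi}-1\bigr)\,dg_\bbH .
\]
The first term is nonzero and the second is $O(\vep)$, so $B(X,g)\ne0$.
\end{proof}

\end{document}
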